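\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}
\newcommand\R{\mathbb R}
\newcommand\A{\mathbb A}
\newcommand\F{\mathbb F}
\newcommand\E{\mathbb E}
\newcommand\N{\mathcal N}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\x{\mathbf x}
\newcommand\D{\mathbf D}
\newcommand\V{\mathsf V}
\newcommand\ab{\mathrm{ab}}
\newcommand\ve{\varepsilon}
\newcommand\pa{\partial}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\curl{curl}
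\DeclareMathOperator\dv{div}
\DeclareMathOperator\pr{pr}

\begin{document}
\title{Asymptotic completeness for magnetic monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour for large time of the Schr\"odinger evolution on the moduli space of $\mathrm{SU}(2)$ monopoles on $\R^3$, for every charge. Each state breaks up into clusters which move apart with constant velocities, each cluster being in a bound state of the moduli space of its own charge. More precisely, wave operators with an explicit logarithmic phase exist and are complete. Hence the scattering operator is unitary and there is no singular continuous spectrum. Every geodesic likewise resolves into clusters with limiting velocities. The proofs rest on an inverse square bound for the Hessian of the centre of a cluster, which is independent of its internal state, and on a description of the metric which remains valid while the clusters themselves grow.
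\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Following Manton \cite{Ma}, the slow motion of $k$ magnetic monopoles is modelled by the Riemannian geometry of the framed moduli space $\N_k$. Classically one studies its geodesics, and quantum mechanically the group $e^{-itH}$ with $H=-\frac12\Delta$. The ends of this space arise from monopoles coming apart into clusters of lower charge. Melrose and Singer \cite{MS} introduced their scattering configuration spaces with this in mind, expecting the boundary faces to correspond to the lower moduli spaces. The dynamical form of that expectation is asymptotic completeness: the lower moduli spaces should account for every possible outcome of a collision. Here we prove this for all $k$.

Recall that $\N_k=\R^3\times M_k$ and that locally the metric splits as $g=k(|dX|^2+d\theta^2)+g^0$, where $X$ is the centre and $\theta$ the phase. Accordingly
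\begin{equation}\label{split}
H=\tfrac k2|v|^2+h,\quad h=\tfrac k2\kappa^2+h^0,\quad v=-ik^{-1}\pa_X,\quad \kappa=-ik^{-1}\pa_\theta .
\end{equation}
Thus $v$ is the velocity and $k\kappa$ the electric charge. A \emph{bound state} is an $L^2$ eigenfunction of $h$ on $M_k$.

For a composition $a=(k_1,\dots,k_s)$ of $k$ let $H_a$ be the sum of the operators \eqref{split} on $\N_a=\N_{k_1}\times\dots\times\N_{k_s}$. Let $\cK_a\subset L^2(\N_a)$ be the subspace on which every factor lies in the closed span of its bound states and the first components of $v_1,\dots,v_s$ increase. We construct a diffeomorphism $\Sigma_a$ which separates a monopole made of distant clusters into a point of $\N_a$. The main result, Theorem~\ref{main}, is that the limits
\begin{gather}
\Omega_a=\lim_{t\to+\infty}e^{itH}\,\Sigma_a^*\,e^{-i(tH_a+K_a\log t)},\label{wave}\\
K_a=\sum_{j<l}\frac{k_jk_l}{|v_j-v_l|}\Big(\frac{|v_j-v_l|^2}2-\frac{(\kappa_j-\kappa_l)^2}2-\frac{h_j^0}{k_j}-\frac{h_l^0}{k_l}\Big),\label{K}
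\end{gather}
exist on $\cK_a$ and that
\begin{equation}\label{complete}
\bigoplus_a\Omega_a:\bigoplus_a\cK_a\longrightarrow L^2(\N_k)\text{ is unitary.}
\end{equation}
No assumption is made on the bound states, which may be embedded in the continuous spectrum or lie at thresholds. In particular the distances between monopoles end up either bounded or comparable to $t$. So the corners of the compactified configuration spaces of \cite{MS,Ko}, which record intermediate scales, carry no probability.

For $k=2$ the metric is explicit, and the dynamics was studied by Atiyah and Hitchin \cite{AH}, Gibbons and Manton \cite{GM1} and Schroers \cite{Sc}. For $k\ge3$ we know of no earlier result covering all states or all geodesics. More is known about the metric. Its form for widely separated monopoles of unit charge was found in \cite{GM2} and established by Bielawski \cite{Bi2}, who also studied clusters \cite{Bi1,Bi3}. Kottke and Singer \cite{KS} gave complete expansions for clusters separating at comparable rates, and a full compactification is announced in \cite{FKS}. We need estimates which are uniform in the size of the clusters, and prove these directly.

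For Schr\"odinger operators with pair potentials, completeness is due to Sigal and Soffer \cite{SS1,SS2}, Graf \cite{Gr} and Derezi\'nski \cite{De}. The second half of this paper uses their ideas, notably Graf's convex functions and Derezi\'nski's control of the size of a cluster, together with the methods of Deift and Simon \cite{DS} and Mourre \cite{Mo}. We treat only the Laplacian on functions, and we do not determine which bound states occur.

\subsection{Forces} Monopoles which are close together have no individual positions. However a group $S$ of them at distance $R$ from the rest has a centre $X_S$, and we show that
\begin{equation}
|\nabla^2X_S|\le CR^{-2}
\end{equation}
whatever $S$ looks like inside. This takes the place of the decay of pair forces. It allows convex functions on $(\R^3)^k$ to be carried over to almost convex functions on $\N_k$.

\subsection{Separation} If the clusters have size $\sigma$ and separation $R$, then $\Sigma_a$ takes the metric to the product metric, plus explicit terms of order $R^{-1}$, plus an error $O(\sigma R^{-2})$. To this order a distant cluster affects the interior of another only by shortening the Higgs field, which amounts to a dilation. This is why $K_a$ commutes with the internal Hamiltonians.

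\subsection{Slow clusters} Since $R$ grows like $t$, the error is integrable once $\sigma=o(t)$ has been improved to $\sigma\le t^\delta$ with $\delta<1$. For potentials this is done using an auxiliary Hamiltonian, obtained by cutting off the interaction between clusters. Here the interaction lies in the metric. Instead we add weak absorbing potentials, in two stages, and show that they do not alter the asymptotics. Once the absorption confines the state, the evolutions on $\N_k$ and $\N_a$ can be compared directly.

The estimates for monopoles which we need are collected in \S\ref{S1}. Centres are treated in \S\ref{S2} and the maps $\Sigma_a$ are constructed in \S\ref{S3}. Convex functions are introduced in \S\ref{S4} and used in \S\ref{S5} to obtain asymptotic velocities. States with no relative velocity are identified in \S\ref{S6}, and the size of clusters is controlled in \S\ref{S7}. The main theorem is proved in \S\ref{S8}, and \S\ref{S9} gives the application to geodesics.

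\section{Monopoles}\label{S1}

\subsection{The moduli space}
Identify $\mathfrak{su}(2)$ with $\R^3$, the bracket being the vector product. A configuration $\A=(A,\Phi)$ is regarded as a connection on $\R\times\R^3$ independent of $x_0$, with $\nabla_0=[\Phi,\cdot\,]$ and curvature $\F$. A variation $\psi=\psi_0+\sum\psi_ae_a$ takes values in $\mathfrak{su}(2)\otimes\mathbb H$. With $\cB(\A)=*F_A-d_A\Phi$ and $e_0=1$,
\begin{gather*}
\cB(\A+\psi)=\cB(\A)+\Im D\psi+\psi\times\psi,\qquad D\psi=\sum_\mu(\nabla_\mu\psi)\bar e_\mu,\\
(\psi\times\psi)_a=[\psi_0,\psi_a]+\tfrac12\epsilon_{abc}[\psi_b,\psi_c].
\end{gather*}
The equation $\Re D\psi=0$ is the gauge condition. The operator $DD^*$ differs from $L=\sum\nabla_\mu^*\nabla_\mu$ by a bracket with $\cB(\A)$.

A monopole of charge $k$ is a solution of $\cB=0$ with $|\Phi|\to1$ and $\int|\nabla\Phi|^2=4\pi k$. A framing is an asymptotically parallel unit section of the plane bundle $\Phi^\perp$ along the positive $x_3$-axis. It determines such a section along every parallel ray, and persists under changes of $\A$ which are $O(|x|^{-2})$.

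We use the following standard facts \cite{AH,JT,Ta1}.
\begin{enumerate}
\item[(a)] The moduli space $\N_k$ of framed monopoles is a connected, complete, Ricci-flat manifold of dimension $4k$. Its tangent space is the $L^2$ kernel of $D$, with $g(\psi,\psi)=\frac1{4\pi}\int|\psi|^2$. A curve of monopoles with $\dot\A=O(|x|^{-2})$ and constant framing has tangent vector $\Pi\dot\A$, where $\Pi$ projects orthogonally onto the kernel. A horizontal curve, one with $D\dot\A=0$, is a geodesic exactly when $\Pi\ddot\A=0$.
\item[(b)] The vector fields $q\,d_A\Phi$, $q\in\mathbb H$, are parallel. They generate the rotation of the framing, for $q=1$, and the translations. Rotations of $\R^3$ lift to isometries.
\item[(c)] The monopoles for which all zeros of $\Phi$ lie in a fixed ball form a relatively compact set. Given $k$ sufficiently separated points, there is a monopole with its zeros at bounded distance from them and unit charge near each.
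\end{enumerate}

\subsection{Uniform estimates}
Let $Z$ be the zero set of $\Phi$ and put $d=1+\dist(\cdot,Z)$. Constants in \S\S\ref{S1}--\ref{S4} depend only on $k$. A bound on a field over $\R^3$ is meant to include its covariant derivatives up to any fixed order. A field is \emph{local} if it is $O(e^{-cd})$.

Let $\eta$ be a smooth function of $|\Phi|$, equal to $0$ below $\frac12$ and to $1$ above $\frac34$, and put $n=\eta\Phi/|\Phi|$. Write $If=|x|^{-1}*f$, so that $-\Delta I=4\pi$. Write $\pa$ for the flat version of $D$ on $\mathbb H$-valued functions, so that $\pa^2=-\Delta$.

\begin{lemma}\label{unif}
The following hold uniformly on $\N_k$.
\begin{enumerate}
\item[(i)] The curvature is bounded, $Z$ is covered by a bounded number of unit balls, $\eta=1$ where $d\ge R_0$, and $[\Phi,\F]$ and $\nabla n$ are local.
\item[(ii)] If $f=O(d^{-4})$ then $w=L^{-1}f$ is $O(d^{-1})$ and $\nabla w=O(d^{-2})$. If $f$ is local then so are $[\Phi,w]$ and $\Delta\langle n,w\rangle$.
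\item[(iii)] A unit tangent vector $\psi$ is $O(d^{-2})$, and $[\Phi,\psi]$ and $\pa\langle n,\psi\rangle$ are local.
\item[(iv)] All $t$-derivatives of the horizontal lift of a unit speed geodesic are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is due to Taubes \cite{JT,Ta2}; we recall why it is uniform. The Bochner formula gives $-\Delta|\F|\le C|\F|^2$. In three dimensions the bound on $\|\F\|_{L^2}$ then bounds $\F$ and its derivatives. Also $1-|\Phi|^2=\frac1{2\pi}I(|\nabla\Phi|^2)$ is bounded in weak $L^3$. So for fixed $\epsilon>0$ the set where $|\Phi|\le\frac34$ or $|\F|+|\nabla\F|\ge\epsilon$ is covered by a bounded number of unit balls.

This set lies within a bounded distance of $Z$. Indeed a sequence of monopoles, translated so that the origin is in the set, subconverges locally to a monopole of positive charge, and the degree of its Higgs field forces nearby zeros. Outside the set, if $\epsilon$ is small, $\xi=[\Phi,\F]$ satisfies $\Delta|\xi|^2\ge c|\xi|^2$. The maximum principle gives the exponential decay.

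In (ii), Kato's inequality gives $|w|\le CI|f|\le Cd^{-1}$. For $d\ge R_0$, and up to local coefficients, $L$ is the sum of $-\Delta$ on the component along $\Phi$ and a covariant Laplacian plus $|\Phi|^2$ on $\Phi^\perp$. By the maximum principle $[\Phi,w]$ is $O(d^{-4})$, or local if $f$ is. The same then holds for $\Delta\langle n,w\rangle$, and the Newton potential gives the bound on the gradient.

In (iii), $L\psi=O(|\F||\psi|)$, so $\psi$ is bounded, and $[\Phi,\psi]$ is local by the same argument. Then $4\pi\varsigma=\pa\langle n,\psi\rangle$ is local and $\langle n,\psi\rangle=\pa I\varsigma=O(d^{-2})$.

Differentiating $D\dot\A=0$ along a geodesic gives
\begin{equation}\label{geod}
\ddot\A=D^*w,\qquad Lw=-2\,\dot\A\times\dot\A,
\end{equation}
with $w$ imaginary. Differentiate \eqref{geod} repeatedly. The inequality $\|w\|_{L^6}\le C\|\nabla w\|_{L^2}$ and elliptic regularity bound each $t$-derivative of $\A$ in turn in every Sobolev space. This is (iv).
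\end{proof}

By interpolation, a function which is local for $|t|\le1$ along a geodesic and has bounded $t$-derivatives has local $t$-derivatives. We use this without comment.

\subsection{Approximate solutions}
Call a configuration \emph{tame} if $|\Phi|\to1$ and the conclusions of Lemma~\ref{unif}(i) hold for it. The proof of part (ii) uses nothing more.

\begin{lemma}\label{ift}
Let $\A$ be tame and $\ve$ small. Suppose that $\delta=O(\ve d^{-2})$ and that $\cB(\A)$ and $\cB(\A+\delta)$ are $O(\ve d^{-4})$. Then there is a unique small imaginary $w$ such that $\A+\delta+D^*w$ is a monopole. It depends smoothly on the data, and $D^*w=O(\ve d^{-2})$.

For $\delta=0$ denote this monopole by $P(\A)$. Along a family with $\dot\A=O(d^{-2})$ the tangent vector of $P(\A)$ is $\Pi\dot\A+O(\ve)$. If $\psi=O(d^{-2})$ and $D\psi=O(\ve d^{-4})$ then $\Pi\psi=\psi+O(\ve)$. Here $\Pi$ is taken at $P(\A)$ and the errors are in $L^2$.
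\end{lemma}

\begin{proof}
The equation is $Lw=-\cB(\A+\delta)+\cdots$. The omitted terms are products of $\cB(\A)$ with $w$, of $\delta$ with $D^*w$, and of $D^*w$ with itself. By Lemma~\ref{unif}(ii) it is solved by contraction in weighted H\"older norms.

Differentiating it along a family and pairing with $\dot w$ bounds $\nabla\dot w$ in $L^2$, and so $\dot w$ in $L^6$. The derivative of $P(\A)$ is $\dot\A+\dot D^*w+D^*\dot w$. The middle term is $O(\ve d^{-3})$. The last differs by $O(\ve d^{-2}|\dot w|)$ from $D_P^*\dot w$, which $\Pi$ annihilates. Finally $\psi-\Pi\psi=D_P^*L_P^{-1}D_P\psi$ and $D_P\psi=O(\ve d^{-4})$.
\end{proof}

\section{Cluster centres}\label{S2}

Off $Z$ the connection projected to $\Phi^\perp$ has curvature $*B$. Here $B$ is a divergence free field with fluxes in $4\pi\mathbb Z$. Let $\phi$ be a smooth function of $|\Phi|^2$ which equals $|\Phi|$ above $\frac12$. Then $Y=\eta B-\nabla\phi$ is local. Define
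\[
4\pi\rho=\Delta\phi,\qquad 4\pi\rho^0=\dv(\eta B).
\]
Thus $\phi=1-I\rho$, the density $\rho$ is local, and $\rho^0$ is supported where $d\le R_0$.

An \emph{$R$-cluster} is a non-empty set $S\subset Z$ at distance at least $R$ from $Z\setminus S$. We always take $R\ge R_1$, for a large constant $R_1$. Write $d_S=1+\dist(\cdot,S)$ and let $\rho_S^0$ be the part of $\rho^0$ near $S$. The charge $k_S=\int\rho_S^0$ is an integer. It is positive if $R_1$ is large, by the limiting argument in the proof of Lemma~\ref{unif}.

To divide up the exponential tails put $\chi_S=\omega_S/\omega_Z$, where
\[
\omega_S(x)=\int_{d_S(y)\le R_0}e^{-\langle x-y\rangle}(1-\eta(y))\,dy .
\]
The product of $\chi_S$ with a local field is $O(e^{-cd_S})$. Now set
\begin{equation}\label{pieces}
\begin{gathered}
\rho_S=\rho_S^0-\tfrac1{4\pi}\dv(\chi_SY),\qquad u_S=I\rho_S,\qquad B_S=-\nabla u_S+\chi_SY,\\
k_SX_S=\int x\,\rho_S .
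\end{gathered}
\end{equation}
All of these are additive in $S$ and depend smoothly on the monopole. Moreover
\begin{equation}\label{sums}
\phi=1-u_Z,\qquad \eta B=B_Z,\qquad \dv B_S=4\pi\rho_S^0 .
\end{equation}
We call $X_S$ the \emph{centre} of $S$.

\begin{proposition}\label{force}
For every $R$-cluster, as functions on the moduli space,
\[
|\nabla X_S|\le C,\qquad|\nabla^2X_S|\le CR^{-2},\qquad|\nabla\Delta X_S|\le CR^{-19/10}.
\]
In particular $\nabla^2X_Z=0$.
\end{proposition}

\begin{proof}
Follow a unit speed geodesic, with $\psi=\dot\A$. By Lemma~\ref{unif}(iv) all $t$-derivatives of $X_S$ are bounded. The right side of the second equation in \eqref{geod} is local. So with $w^n=\langle n,w\rangle$ the vector field $\nu=\Delta w^n/4\pi$ is local, and $w^n=-I\nu$. Since $\ddot\Phi=\sum\nabla_aw_a$, the function $\ddot\phi-\dv w^n$ is local.

Let $\chi$ be a fixed cutoff, equal to $1$ within $R/3$ of $S$ and to $0$ beyond $2R/3$, with $j$th derivatives $O(R^{-j})$. Then
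\begin{equation}\label{acc}
k_S\ddot X_S=-\int\chi\,\nu+O(e^{-cR}).
\end{equation}
Indeed by additivity we may assume that $S$ has diameter $O(R)$ and contains the origin. Then $k_S\ddot X_S=\int\chi\,x\,\ddot\rho+O(e^{-cR})$, and we integrate by parts.

To estimate \eqref{acc} we pair \eqref{geod} with $\Phi$. The equation $D\psi=0$ reads $[\Phi,\psi]=\sum_b(\nabla_b\psi)e_b$, and the form $\langle\psi e_b,e_a\psi'\rangle$ is symmetric. Hence
\[
\langle\Phi,(\psi\times\psi)_a\rangle=-\tfrac12\langle[\Phi,\psi],e_a\psi\rangle=-\tfrac14\sum_b\pa_b\langle\psi e_b,e_a\psi\rangle .
\]
On the support of $\nabla\chi$, which has volume $O(R^3)$, we have $\psi=O(R^{-2})$. So $\int\chi\langle\Phi,Lw\rangle=O(R^{-2})$. On the other hand $L\Phi=0$, so $\langle\Phi,Lw\rangle$ is the divergence of $w^n\nabla\phi-\phi\nabla w^n$ plus a local field. Therefore $\int\chi(\phi\nu-w^n\rho)=O(R^{-2})$, which is to say
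\begin{equation}\label{green}
\int\chi\,\nu=\int\Psi\,\nu+O(R^{-2}),\qquad \Psi(x)=\int\frac{\chi(x)-\chi(y)}{|x-y|}\rho(y)\,dy .
\end{equation}
Since $\chi$ is constant on balls of radius $R/12$ about points within $R/4$ of $Z$, we have $|\Psi|\le CR^{-1}$ and $|\nabla\Psi|\le CR^{-2}$.

The first of these bounds shows that the integral of $\nu$ over any $R$-cluster is $O(R^{-1})$, and in particular that $\int\nu=0$. We feed this back into \eqref{green}. Choose a bounded number of points $z_i\in Z$ whose unit balls cover $Z$. Let $\nu_i$ be the integral of $\nu$ over the set of points nearest to $z_i$, so that
\[
\int\Psi\nu=\sum\Psi(z_i)\nu_i+O(R^{-2}).
\]
Sum by parts along a spanning tree of minimal length for the $z_i$. Removing an edge of length $l$ divides the points into two sets at distance $l$, and the sum of the $\nu_i$ over either set is $O((1+l)^{-1})$. Across the edge $\Psi$ changes by $O(lR^{-2})$. So each edge contributes $O(R^{-2})$, and $\ddot X_S=O(R^{-2})$.

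Interpolating with the higher $t$-derivatives shows that the third derivative is $O(R^{-19/10})$. This bounds the symmetric part of $\nabla^3X_S$, whose trace is $\nabla\Delta X_S$ because the Ricci tensor vanishes.
\end{proof}

Put $\E=(\R^3)^k$. The \emph{positions} $\x\in\E$ of a monopole, defined up to order, are obtained by dividing $Z$ into minimal $R_1$-clusters and listing each centre $X_S$ exactly $k_S$ times. Along a path of length $l$ they move by at most $C(1+l)$.

\section{Separation of clusters}\label{S3}

Fix $a=(k_1,\dots,k_s)$ with $s\ge2$. Let $\cC\subset(\R^3)^s$ be the chamber where the first components of $X_1,\dots,X_s$ increase. On it put
\[
R=\Big(\sum_j\big((X_{j+1}-X_j)\cdot e_1\big)^{-2}\Big)^{-1/2}.
\]
Consider either a point of $\N_a$, or a monopole of charge $k$ whose zeros are divided into clusters of charges $k_j$. In both cases there are sets of zeros $S_j$ with centres $X_j$. We assume that $X\in\cC$ and set
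\[
\sigma=1+\max_j\sup_{x\in S_j}|x-X_j|,\qquad\ve=\sigma R^{-2}.
\]
In the next statement $v_j,\kappa_j,h_j^0$ and $H_a$ stand for the symbols of these operators.

\begin{proposition}\label{sep}
There are $\epsilon_1,\epsilon_2>0$ and a translation equivariant diffeomorphism $\Sigma_a$ from an open set $\cU\subset\N_k$, containing $\{\sigma<\epsilon_2R\}$, onto $\cV=\{\sigma<\epsilon_1R\}\subset\N_a$, with the following properties. It changes the positions by $O(1)$ and the $dX_j$ by $O(\ve)$. It takes the symbol of $H$ to $H_a+W+O(\ve H_a)$, where
\begin{equation}\label{W}
\begin{split}
W={}&\sum_{j<l}\frac{k_jk_l}{|X_j-X_l|}\Big(\frac{|v_j-v_l|^2}2-\frac{(\kappa_j-\kappa_l)^2}2-\frac{h_j^0}{k_j}-\frac{h_l^0}{k_l}\Big)\\
&+\sum_{j\ne l}k_jk_l\,\kappa_j\,\omega(X_j-X_l)\cdot(v_j-v_l)
\end{split}
\end{equation}
and $\omega(y)=(e_3\times y)\int_0^\infty|y+se_3|^{-3}ds$.
\end{proposition}

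\begin{proof}
We define $\Sigma_a$ on $\{\sigma<\epsilon_0R\}$, with $\epsilon_0$ small, then compute its derivative, and finally show that it is bijective over $\cV$.

\emph{Construction.} Index the quantities \eqref{pieces} by $j$, and let a prime denote the sum over all $l\ne j$. On the ball $U_j$ of radius $R/2$ about $X_j$ let $a'$ be the potential of $B'$ in the radial gauge about $X_j$, and put
\begin{equation}\label{Aj}
\A_j=\A+n\alpha,\qquad\Re\alpha=u'-u'(X_j),\qquad\Im\alpha=-a'.
\end{equation}
In the outer half of $U_j$ cut off the exponentially small part of the connection which does not preserve $n$. By \eqref{sums}, $\A_j$ is then abelian near $\pa U_j$, with field $B_j$ and with Higgs field of length $\mu_j-u_j$, where
\[
\mu_j=1-u'(X_j)=1-\sum_{l\ne j}\frac{k_l}{|X_j-X_l|}+O(\ve).
\]
These abelian data extend $\A_j$ to all of $\R^3$, uniquely up to gauge. To frame it, transport the framing of $\A$ down the ray $X_j+\R_+e_3$ to the outer half of $U_j$, and then back to infinity using $\A_j$.

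Since $|\alpha|\le C(\sigma+d)R^{-2}$, while $\nabla n$ is local and $B_l+\nabla u_l=O(e^{-cd_l})$, we have $\cB(\A_j)=O(\ve e^{-cd_j})$. Dilate $\A_j$ about $X_j$ so that its Higgs field has length $1$ at infinity, and apply the map $P$ of Lemma~\ref{ift}. The result is the $j$th component of $\Sigma_a$. It is smooth and equivariant. Zeros move by $O(1)$ and their degrees are preserved, so the positions change by $O(1)$.

\emph{Tails of tangent vectors.} Move along a unit speed geodesic, with $\psi=\dot\A$. Over $(t,x)$-space the bundle $\Phi^\perp$ has curvature $dt\wedge\dot a+*B$, say. Put $\psi^\ab=\dot\phi+\eta\dot a$, so that $\psi-n\psi^\ab$ is local. The field $J=\curl\Im\psi^\ab-\pa_t(\eta B)$ is supported where $d\le R_0$. If $J_l$ is its part near $S_l$ then $\dot B_l+J_l$ is divergence free. Let $\psi_l^\ab$ be the decaying $\mathbb H$-valued function with
\[
\Re\psi_l^\ab=-\dot u_l,\qquad\curl\Im\psi_l^\ab=\dot B_l+J_l,\qquad\dv\Im\psi_l^\ab=\chi_l\dv\Im\psi^\ab .
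\]
These sum to $\psi^\ab$, and $4\pi\varsigma_l=\pa\psi_l^\ab$ is $O(e^{-cd_l})$. So $\psi_l^\ab=\pa I\varsigma_l$ and, with $q_l=\int\varsigma_l\in\mathbb H$,
\begin{equation}\label{tail}
\psi_l^\ab=-q_l\nabla|x-X_l|^{-1}+O(\sigma|x-X_l|^{-3}),\qquad|x-X_l|\ge2\sigma .
\end{equation}
Comparing real parts gives $q_l=k_l(\kappa_l+\dot X_l)$, for some real numbers $\kappa_l$.

Let $\psi_j$ be $\psi-n\psi^{\ab\prime}$ in the inner half of $U_j$ and $n\psi_j^\ab$ outside $U_j$, joined by the cutoff used above. Then $D_{\A_j}\psi_j=O(\ve e^{-cd_j})$. Let $\|\cdot\|^2$ denote $\frac1{4\pi}\int|\cdot|^2$. The local functions $|\psi_j|^2-|\psi_j^\ab|^2$ sum to $|\psi|^2-|\psi^\ab|^2$ up to $O(R^{-2})$ in $L^1$. Also $\frac1{4\pi}\int\langle\psi_j^\ab,\psi_l^\ab\rangle=\int\langle\varsigma_j,I\varsigma_l\rangle$. Therefore
\begin{equation}\label{norm}
\|\psi\|^2=\sum_j\|\psi_j\|^2+\sum_{j\ne l}\frac{\langle q_j,q_l\rangle}{|X_j-X_l|}+O(\ve).
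\end{equation}
Integration by parts shows that the inner product of $\psi_j$ with $q\,d\Phi_j$ is $\mu_j\langle q_j,q\rangle+O(\ve)$, and that $\|d\Phi_j\|^2=k_j\mu_j+O(\ve)$. So
\begin{equation}\label{dec}
\psi_j=k_j^{-1}q_j\,d\Phi_j+\psi_j^0,
\end{equation}
with $\psi_j^0$ orthogonal to $\mathbb H\,d\Phi_j$ up to $O(\ve)$. (For a single cluster the same computation is exact, and identifies $X_Z$ with the centre $X$ in \eqref{split}.)

\emph{The derivative.} On $U_j$ we have $\dot a'=\Im\psi^{\ab\prime}+d\xi$ with $d\xi=O(R^{-2})$ and $\xi(X_j)=0$. Apply the infinitesimal gauge transformation which removes $d(\xi n)$. Continue the gauge outside $U_j$ so that the curvature over $(t,x)$-space is $dt\wedge\Im\psi_j^\ab+*B_j$. Differentiating \eqref{Aj} then gives
\begin{equation}\label{Adot}
\dot\A_j=\psi_j+\dot\mu_j\,n+O(\ve e^{-cd_j}),\qquad\dot\mu_j=O(R^{-2}).
\end{equation}

In this gauge the framing turns. On $U_j$ the connections of $\A$ and $\A_j$ over $(t,x)$-space differ by $a'+\xi\,dt$. This form vanishes along the ray and along the path of $X_j$. By Stokes' theorem on the surface swept out by the ray, and \eqref{tail}, the framing turns at the rate
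\begin{equation}\label{tau}
\begin{split}
\tau_j&=\int_0^\infty\big(e_3\cdot\Im\psi^{\ab\prime}+B'\cdot(\dot X_j\times e_3)\big)(X_j+se_3)\,ds\\
&=\sum_{l\ne j}k_l\Big(\frac{\kappa_l}{|X_j-X_l|}+\omega(X_j-X_l)\cdot(\dot X_j-\dot X_l)\Big)+O(\ve).
\end{split}
\end{equation}
The overall sign is fixed by the case $\psi=d_A\Phi$, in which every phase must turn at unit rate.

Next consider the dilation. The variation of its factor contributes $-\dot\mu_j/\mu_j$ times the field with components $\Phi_j+\nabla_{x-X_j}\Phi_j$ and $\iota_{x-X_j}F$. By the multipole expansion this field is $\mu_jn+O(\sigma d_j^{-2})$. So it cancels the second term of \eqref{Adot} up to $O(\ve d_j^{-2})$.

The dilation multiplies squared norms by $\mu_j$, and carries $d\Phi_j$ to $\mu_j$ times the generator of the phase. The translation in \eqref{dec} is preserved, since the centre of dilation moves with it. By Lemma~\ref{ift} the $j$th component of $d\Sigma_a(\psi)$ therefore has, up to $O(\ve)$, translation part $\dot X_j$, phase part $\dot\theta_j=\mu_j\kappa_j+\tau_j$, and $g_j^0$ equal to $\mu_j\|\psi_j^0\|^2$.

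Put $V_{jj}=k_j\mu_j$ and $V_{jl}=k_jk_l/|X_j-X_l|$. Then \eqref{norm}, \eqref{dec} and \eqref{tau} say that, up to $O(\ve)$,
\begin{gather*}
g=\sum_{j,l}V_{jl}(\dot X_j\cdot\dot X_l+\kappa_j\kappa_l)+\sum_j\mu_j^{-1}g_j^0,\\
\sum_lV_{jl}\kappa_l=k_j\Big(\dot\theta_j-\sum_{l\ne j}k_l\,\omega(X_j-X_l)\cdot(\dot X_j-\dot X_l)\Big).
\end{gather*}
So $k_j\kappa_j$ is the momentum dual to $\theta_j$. Inverting this quadratic form to first order in $R^{-1}$ gives \eqref{W}.

\emph{Bijectivity.} We now know that $\Sigma_a$ is a local diffeomorphism which changes lengths by a bounded factor. Take $\epsilon_1\ll\epsilon_0$. Paths in $\cV$ can be lifted, because $\N_k$ is complete and a lift cannot leave $\{\sigma<\epsilon_0R\}$. So $\cU=\Sigma_a^{-1}\cV$ covers $\cV$. It is non-empty by (c) of \S\ref{S1}, and $\cV$ is connected since the centres can be moved apart at will.

To count the sheets, fix the components in the $M_{k_j}$ and let $R\to\infty$. A ball of fixed radius about such a point is evenly covered. So it suffices to show that two preimages $\A$ and $\tilde\A$ are at distance $o(1)$.

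By construction there are isomorphisms of framed bundles under which
\[
\tilde\A_j-\A_j=(\tilde\mu_j-\mu_j)n+\delta_j,\qquad\delta_j=o(1)\,d_j^{-2}.
\]
We may arrange that they preserve $n$ away from the zeros. Let $\delta_j^\ab$ be the abelian part of $\delta_j$ there. Its real part is $u_j-\tilde u_j$ and its imaginary part has curl $\tilde B_j-B_j$.

By \eqref{Aj}, after a gauge transformation $\exp(\xi n)$ with $\xi(X_j)=0$ and $d\xi=o(R^{-2})$, we have
\[
\tilde\A-\A=\delta_j+n\sum_{l\ne j}\delta_l^\ab+o(1)e^{-cd}\quad\text{on }U_j.
\]
Outside the inner halves of the balls both monopoles are abelian up to exponentially small terms. There we can identify the framed bundles so that the difference is $n\sum\delta_l^\ab$ up to such terms. Near $\pa U_j$ the two identifications differ by a constant angle $\vartheta_j$. This angle is $o(1)$, because the framings agree and the $\delta_l^\ab$ have integral $o(1)$ along the ray. Applying $\exp(\vartheta_jn)$ on $U_j$ we obtain a global framed isomorphism with $\tilde\A-\A=\delta=o(1)\,d^{-2}$.

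Finally $\cB(\A+s\delta)=-s(1-s)\,\delta\times\delta$. So Lemma~\ref{ift} turns this segment into a path of monopoles of length $o(1)$.
\end{proof}

\section{Adapted functions}\label{S4}

This section and the next apply both to $\N_k$ and to a product $\N_a$, and we write $H$ for the Hamiltonian of either. On a product the positions are those of all the factors, and `symmetric' refers only to permutations within each factor. Let $\cH^m$ be the Sobolev scale of $H$, with norms $\|\cdot\|_m$. Bounds on forms refer to $\cH^1$.

\begin{definition}
A smooth symmetric function $G$ on $\E$ is \emph{adapted at scale $\ell$} if $\pa_{x_i}G=\pa_{x_j}G$ wherever $|x_i-x_j|<\ell$.
\end{definition}

Let $\ell$ be large and divide the zeros into any clusters of diameter less than $\ell/2$. By the additivity of $k_SX_S$, using their centres in place of $\x$ does not change the value of $G$. So $\hat G=G(\x)$ is a smooth function on the moduli space. In the same way the tensor $G''(d\x,d\x)$ is well defined.

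\begin{lemma}\label{hess}
If $G$ is adapted at scale $\ell$ then, with supremum norms,
\begin{gather*}
\nabla^2\hat G=G''(d\x,d\x)+O(\ell^{-1}\|G''\|),\\
|\nabla\Delta\hat G|+|\nabla(G''(d\x,d\x))|\le C(\|G'''\|+\ell^{-9/10}\|G''\|).
\end{gather*}
\end{lemma}

\begin{proof}
Use $c\ell$-clusters of diameter less than $\ell/2$. The first error is $\sum k_S\,y_S\cdot\nabla^2X_S$, where $y_S=\pa_{x_i}G$ for any $i$ belonging to $S$. By symmetry $|y_S-y_{S'}|\le C\|G''\|\,|X_S-X_{S'}|$ within each factor. Sum by parts along a minimal spanning tree for the clusters of each factor, using $\nabla^2X_Z=0$. By Proposition~\ref{force} an edge of length $l\ge c\ell$ contributes $O(\|G''\|\,l\cdot l^{-2})$. The second estimate follows in the same way.
\end{proof}

Let $\D=\pa_t+i[H,\cdot\,]$ and, for time-dependent $G$, put $b_G=\D\hat G$. This is a symmetric operator of first order. The usual commutator formula and Lemma~\ref{hess} give
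\begin{equation}\label{comm}
\D b_G=Q_G+O(\|G'''\|+\ell^{-9/10}\|G''\|).
\end{equation}
Here primes denote derivatives in $x$. The form $Q_G(u)$ is the integral of the Hessian of $G$ in $(t,x)$, evaluated as a Hermitian form on the vector $(u,-i\,d\x(\nabla u))$.

For a partition $b$ of $\{1,\dots,k\}$ let $\pr_b$ be the orthogonal projection of $\E$ onto the corresponding diagonal. The following construction is due to Graf \cite{Gr}; see also \cite{De,DG}.

\begin{lemma}\label{graf}
There are convex functions $r\ge|y|$ and $\Gamma$ on $\E$, adapted at scale $1$, with the following properties. The function $\Gamma-\frac12|y|^2$ and its derivatives are bounded. The function $r-|y|$ and its derivatives by $\pa_y$ and $y\cdot\pa_y$ are $O(|y|^{-1})$ at infinity. For each $y$ there is an average $p(y)$ of projections $\pr_b$, over partitions whose blocks have diameter at most $C$ at $y$, such that $\Gamma''\ge p$ and $r''\ge c\langle y\rangle^{-3}p$.
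\end{lemma}

\begin{proof}
Take a large constant $A$. For $b$ with $k-m$ blocks let the parameter $\nu_b$ have a smooth probability density supported in $[A^m,2A^m]$, depending only on $m$. Let $2\Gamma$ and $r$ be the averages, over independent $\nu_b$, of $\max_b(|\pr_by|^2+\nu_b)$ and of its square root. Both are convex. Their Hessians dominate the average of the Hessians of the maximizing terms.

Suppose that $b$ is maximizing. Comparison with the finest partition gives $|y-\pr_by|^2\le2A^m$. Comparison with the partitions which merge two blocks shows that the centres of the blocks are at least $((A-2)A^m/k)^{1/2}$ apart. For large $A$, points in different blocks are therefore at distance at least $1$, so the functions are adapted.

Finally the averaging is a convolution in the variables $|y-\pr_by|^2$, and the result is independent of any of these once it is large. This gives the bounds on derivatives.
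\end{proof}

Composing with $\epsilon\nabla\Gamma(y/\epsilon)$ shows that adapted functions in $C_c^\infty(\E)$ are dense among the symmetric functions vanishing at infinity. It also provides adapted cutoffs.

\section{Asymptotic velocity}\label{S5}

Besides $e^{-itH}$ we shall need, for large $t$, the \emph{evolutions}
\begin{equation}\label{evol}
i\pa_tu=(H+W(t)-i\Lambda(t))u,\qquad\Lambda=t^{-3/4}\lambda .
\end{equation}
Here $W(t)=\nabla^*w\nabla$ for a real symmetric tensor $w=O(t^{-1})$ whose first and second derivatives in space and time are $O(t^{-2})$. The function $\lambda\ge0$ is smooth and bounded, with $\nabla\lambda^{1/2}$ and $\nabla^2\lambda$ of size $O(t^{-9/10})$.

The propagators $U(t,T)$, $t\ge T$, are contractions on $L^2$. Differentiate the form of $1+H+W$, and the norm of $(H+W)u$, using Bochner's identity $\|\nabla^2u\|=\|\Delta u\|$. All error terms are integrable in $t$. It follows that the propagators and their adjoints are uniformly bounded on $\cH^m$ for $|m|\le2$, and that
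\begin{equation}\label{neg}
\int_T^\infty N_t(u(t))\,dt\le C\|u(T)\|_1^2,\qquad N_t(u)=t^{-11/10}\|u\|_1^2+\int\Lambda(|u|^2+|\nabla u|^2).
\end{equation}

A non-negative form is \emph{integrable} for the evolution if it satisfies the bound in \eqref{neg}. A form $A$ is \emph{dominated} by a non-negative form $P$ if $|A(u',u)|^2\le CP(u')P(u)$. It is \emph{negligible} if it is dominated by $N_t$. From now on $\D$ includes the commutator with $W$. This commutator is negligible for the $b_G$ with bounded $G'$ used below, since it is $O(t^{-1}\ell^{-1})$ and $\ell\ge ct^{2/3}$.

\begin{lemma}\label{grafest}
Let $f\in C_c^\infty(\E)$ be adapted and $G=tf(x/t)$. Then $\D b_G$ is dominated by a form which is integrable for every evolution.
\end{lemma}

\begin{proof}
Put $G_1=\epsilon t\,r(x/\epsilon t)$. For functions of this type the Hessian in $(t,x)$ is the Hessian in $x$ evaluated on $\dot x-x\dot t/t$. So $Q_{G_1}\ge0$. The operator $b_{G_1}$ is bounded from $\cH^1$ to $L^2$. The error in \eqref{comm} and the terms involving $\Lambda$ are negligible. Integrating $\frac d{dt}\langle u,b_{G_1}u\rangle$ shows that $Q_{G_1}$ is integrable.

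If $\epsilon$ is small then $f''=\pr_bf''\pr_b$ for all the partitions $b$ which Lemma~\ref{graf} attaches to $y/\epsilon$. Hence $\pm Q_G\le CQ_{G_1}$.
\end{proof}

\begin{proposition}\label{vel}
There is a spectral measure $\V$ on $\E$ modulo permutations, commuting with $H$, such that for every bounded continuous symmetric $f$
\[
e^{itH}f(\x/t)e^{-itH}\longrightarrow\int f\,d\V\quad\text{strongly as }t\to+\infty .
\]
\end{proposition}

\begin{proof}
Let $f$ and $G$ be as in Lemma~\ref{grafest} and let $u\in\cH^1$. By that lemma and the Cauchy--Schwarz inequality, $e^{itH}b_Ge^{-itH}u$ converges in $\cH^{-1}$. So does its mean over time, which is $e^{itH}f(\x/t)e^{-itH}u+O(t^{-1})$. This is bounded in $\cH^1$, so it converges in $L^2$.

By density the limits exist for all $f$ vanishing at infinity, and they form a $*$-homomorphism. They commute with $H$ because $[H,f(\x/t)]=O(t^{-1})$. No mass escapes, since $\|\,|\x|e^{-itH}u\|\le Ct$ for $u\in C_c^\infty$.
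\end{proof}

\section{Bound states}\label{S6}

Here we work on $M_k$, with positions measured from the centre. Let $\cT$ be the set of \emph{thresholds}. These are the sums $E_1+\dots+E_s$, where $s\ge2$, $k_1+\dots+k_s=k$ and $E_j$ is an eigenvalue of $h$ on $M_{k_j}$.

\begin{proposition}\label{bound}
The set $\cT$ is closed and countable. The eigenvalues of $h$ outside $\cT$ have finite multiplicity and accumulate only in $\cT$. A state has asymptotic velocity zero if and only if it lies in the closed span of the bound states.
\end{proposition}

\begin{proof}
The first claim follows by induction from the second for lower charges, since all the sets involved are bounded below. Fix $E\notin\cT$ and put $e(w)=\|(h-E)w\|_{-1}$, so that $\|w\|_1\le C(\|w\|+e(w))$. We shall find an adapted $G$ of quadratic growth and a compact set $K$ such that
\begin{equation}\label{mourre}
\langle w,i[h,b_G]w\rangle\ge c\|w\|^2-Ce(w)^2-C\|1_Kw\|^2 .
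\end{equation}

First consider $\N_a/\R^3=\R^{3s-3}\times M_a$, where $s\ge2$ and $M_a=\prod M_{k_j}$. Let $p$ be the momentum in the first factor. For compact $K'\subset M_a$ and $\epsilon>0$ we have
\begin{equation}\label{rage}
\|1_{K'}w\|\le\epsilon\|w\|+C_0\|pw\|+C(K',\epsilon)\,e(w),
\end{equation}
with $C_0$ depending only on $E$. To see this take the Fourier transform. For $|p|^2\ge\dist(E,\cT)$ the second term suffices. Otherwise $E-\frac12|p|^2$ ranges over a compact set containing no eigenvalue on $M_a$. A sequence violating the inequality would then converge weakly, and strongly on $K'$, to an eigenfunction.

We choose scales $\ell_1\ll\ell_2\ll\cdots\ll\ell_{k^2+1}$. For any monopole there is a $j$ such that no distance between two positions lies in $[\ell_j,\ell_{j+1})$. So outside a compact set $K$, each monopole consists for some $j$ of at least two clusters, of size $O(\ell_j)$ and at distance $\ell_{j+1}$ or more. There is a finite set of choices of axes such that for one of them $R\ge c\ell_{j+1}$. This covers $M_k\setminus K$ by sets $O$, labelled by $j$, the composition and the axes, whose number is independent of the scales.

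For each $O$ put $\vartheta=(1-\dist(\cdot,O)/c_1\ell_{j+1})_+$. If $c_1$ is small, Proposition~\ref{sep} applies near the support of $\vartheta$ and identifies the metrics up to $O(\ell_{j+1}^{-1})$. Put $G_j=\ell^2\Gamma(x/\ell)$ with $\ell=c_2\ell_{j+1}$. If $c_2$ is small, the partitions in Lemma~\ref{graf} refine the clusters on this support. So there $\sum_l|dX_l|^2\le CG_j''(d\x,d\x)$. Applying \eqref{rage} to $\vartheta w$ gives
\[
\|1_Ow\|\le C\epsilon\|w\|+C\,Q_{G_j}(w)^{1/2}+C_j\big(e(w)+\ell_{j+1}^{-1}\|w\|_1\big).
\]
Here $C$ is independent of $\epsilon$ and the scales, and $C_j$ depends only on $\epsilon$ and $\ell_j$. Choose $\epsilon$ small, then $\ell_1$ large, and then each $\ell_{j+1}$ large compared with $C_j$. Sum over $O$ and put $G=\sum G_j$. The error in \eqref{comm} is $O(\ell_2^{-9/10})$, so \eqref{mourre} follows.

The group generated by $b_G$ preserves $\cH^1$ and the commutator is a bounded form on $\cH^1$. Hence the virial theorem holds \cite[Ch.~6, 7]{ABG}, and the left side of \eqref{mourre} vanishes on eigenfunctions. By local compactness this gives the second claim.

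Now suppose that $E$ is not an eigenvalue either. For a small open interval $J$ about $E$ the last two terms in \eqref{mourre} can be absorbed on the range of $1_J(h)$. For $w=f(h)w_0$, with $f\in C_c^\infty(J)$ and $w_0\in C_c^\infty$, the expectation of $\hat G$ in $e^{-ith}w$ is then at least $ct^2\|w\|^2-O(t)$. By finite propagation speed for the wave equation \cite{CGT}, the region $|\x|\ge Ct$ contributes $o(1)$ to it. So the square of the asymptotic velocity is bounded below by a positive constant on the range of $1_J(h)$.

The states of velocity zero therefore have spectral measure carried by a countable set, and lie in the span of the bound states. The converse is clear.
\end{proof}

\section{Slow clusters}\label{S7}

Fix $a$ with $s\ge2$ and a compact set $\Theta\subset\cC$. Regard $\Theta$ as a subset of the diagonal of $a$ in $\E$, by repeating the $j$th point $k_j$ times. We work on $\N_k$ or $\N_a$, with $W(t)$ fixed. On $\N_k$, sets and functions defined near $\Theta$ are extended to be invariant under all permutations.

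\begin{definition}
A family $u(t)$, bounded in $\cH^1$, is an \emph{asymptotic solution} of an evolution if $\sup_{t\ge T}\|U(t,T)u(T)-u(t)\|\to0$ as $T\to\infty$. It is \emph{localized} if its norm on $\{\x/t\notin O\}$ tends to zero for every neighbourhood $O$ of $\Theta$.
\end{definition}

Thus an asymptotic solution is approximated in $L^2$, to any accuracy and for all large $t$, by exact solutions with a common bound in $\cH^1$. Its norm has a limit.

Choose adapted cutoffs $j_0,\dots,j_3$ on $\E$, with $j_0=1$ near $\Theta$ and each later one equal to $1$ near the support of its predecessor. The support of $j_3$ is taken so close to $\Theta$ that Proposition~\ref{sep} applies when $\x/t$ lies in it and $t$ is large. Put
\begin{equation}\label{G}
G=j_3(x/t)\,\ell\,r\big((x-\pr_ax)/\ell\big),\qquad\ell=t^{2/3},\qquad\gamma=\tfrac1{20},\qquad\delta=\tfrac{39}{40}.
\end{equation}
Where $j_3=1$ the function $\hat G$ is the size of the clusters, up to a constant factor and an error $O(\ell)$. Let $\chi$ decrease from $1$ on $(-\infty,1]$ to $0$ on $[2,\infty)$, with $(1-\chi^2)^{1/2}$ and $(-\chi\chi')^{1/2}$ smooth. We consider three strengths of absorption,
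\[
\lambda_0=0,\qquad\lambda_1=(1-j_1(\x/t))^2,\qquad\lambda_2=\lambda_1+(1-\chi(\hat G/2t^\delta))^2 .
\]

\begin{proposition}\label{slow}
A localized asymptotic solution of any one of these three evolutions is an asymptotic solution of all three. Its norm on $\{\hat G>t^\delta\}$ tends to zero.
\end{proposition}

The proof occupies the rest of the section. The evolutions are compared by a variant of the method of \cite{DS}.

\begin{lemma}\label{ds}
Let $U$ and $U'$ be evolutions which differ only in their absorptions $\Lambda$ and $\Lambda'$. Let $J(t)$ be symmetric and uniformly bounded from $\cH^1$ to $L^2$. Suppose that $\D J-\Lambda'J-J\Lambda$ is dominated by a form which is integrable for both. If $u$ is an asymptotic solution of $U$ and $Ju-u\to0$ in $\cH^{-1}$, then $u$ is an asymptotic solution of $U'$.
\end{lemma}

\begin{proof}
Let $u_1$ be a solution of $U$ within $\epsilon$ of $u$ for large $t$, and put $u'=U'(t,T)u(T)$. By the hypothesis and the Cauchy--Schwarz inequality, the variation of $\langle u',Ju_1\rangle$ over $[T,\infty)$ tends to zero as $T\to\infty$. Hence $\langle u'(t),u(t)\rangle=\|u(T)\|^2+O(\epsilon)+o(1)$, uniformly for $t\ge T$. Since $\|u'(t)\|\le\|u(T)\|$, it follows that $\|u'-u\|^2\le C\epsilon+o(1)$.
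\end{proof}

To pass between $\lambda_0$ and $\lambda_1$, take $J=b_{tj_0(x/t)}$. It is supported where $\lambda_1=0$, and is the identity where $\x/t$ is near $\Theta$. So Lemmas~\ref{grafest} and~\ref{ds} apply in both directions.

It remains to pass between $\lambda_1$ and $\lambda_2$. In the rest of the section the evolution is one of these two. Write $b=b_G$.

\subsection{Cutting off the rate of growth}
The function $\ell r(x/\ell)$ is jointly convex in $(\ell,x)$, its derivative in $\ell$ is bounded, and $\ddot\ell=O(t^{-4/3})$. Also $\ell^{-19/10}=t^{-19/15}$. So \eqref{comm} gives
\begin{equation}\label{Db}
\D b=Q+O(t^{-19/15})+E,\qquad Q\ge0 .
\end{equation}
The coefficients of $Q$ are $O(\ell^{-1})$ and their derivatives are $O(\ell^{-2})$. The form $E$ is $O(t^{-1})$ and comes from the derivatives of $j_3$. It is supported at distance at least $ct$ from the set where $\lambda<1$.

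Choose a real $f$ with $\hat f\in C_c^\infty$ and $\int f^2=1$, and put
\[
F(s)=\int_s^\infty f^2,\qquad\beta=t^{2\gamma}b-t^\gamma .
\]
Thus $F(\beta)$ is a cutoff to $b\le t^{-\gamma}$. The group $e^{is\beta}$ is a weighted flow along $t^{2\gamma}\nabla\hat G$. For bounded $s$ it moves supports by $O(t^{2\gamma})$. By Lemma~\ref{hess} it is uniformly bounded on $\cH^1$, and conjugation by it changes $Q$ by $O(t^{2\gamma}\ell^{-2})$. Its commutator with a function of gradient $O(\varrho^{-1})$ is $O(|s|t^{2\gamma}\varrho^{-1})$.

Now $s\hat F(s)$ is bounded with compact support, and
\[
\D e^{is\beta}=i\int_0^se^{is'\beta}(\D\beta)e^{i(s-s')\beta}ds',\qquad\D\beta=t^{2\gamma}\D b+t^{-1}(2\gamma\beta+\gamma t^\gamma).
\]
It follows that, up to negligible forms,
\begin{equation}\label{out}
\D F(\beta)=-P_-,\qquad P_-=f(\beta)\big(t^{2\gamma}Q+t^{-1}(2\gamma\beta+\gamma t^\gamma)_+\big)f(\beta)\ge0 .
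\end{equation}
Indeed the errors are $O(t^{2\gamma-19/15})$ and $O(t^{4\gamma-4/3})$, the term from $E$ is controlled by the absorption since $t^{2\gamma-1}\le t^{-3/4}$, and taking the positive part costs $O(t^{-\infty})$.

The product of $\Lambda$ with $F(\beta)$ is also negligible, as one sees by commuting $\Lambda^{1/2}$ through. Since $F(\beta)$ is bounded, $P_-$ is integrable.

\subsection{Cutting off the size}
Let $\varrho=c_1t^\delta+L$, where $c_1>0$ is fixed and $L\ge0$ is arbitrary. Write $\chi$ for $\chi(\hat G/\varrho)$ and put $J=\chi F(\beta)\chi$. Up to negligible forms $\D\chi$ is $\varrho^{-1}\chi'\,(b-\hat G\dot\varrho/\varrho)$. On the support of $\chi'$ we have $\hat G\dot\varrho/\varrho\ge\dot\varrho\gg t^{-\gamma}$. So we can define
\[
\theta=(-2\chi\chi')^{1/2},\qquad\theta_1=\theta\,(\hat G\dot\varrho/\varrho-2t^{-\gamma})^{1/2},
\]
and both have gradient $O(\varrho^{-1})$. Commuting these functions through $b$ and $F(\beta)$ we find that, up to forms which are negligible uniformly in $L$,
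\begin{equation}\label{in}
\begin{gathered}
\D J=P_+-\chi P_-\chi,\\
P_+=\varrho^{-1}\big(\theta\,(2t^{-\gamma}-b)_+F(\beta)\,\theta+\theta_1F(\beta)\theta_1\big)\ge0 .
\end{gathered}
\end{equation}
Here the positive part again costs $O(t^{-\infty})$, since $2t^{-\gamma}-b=t^{-2\gamma}(t^\gamma-\beta)$.

With $\chi_1=(1-\chi^2)^{1/2}$, the sum $\chi P_-\chi+\chi_1P_-\chi_1$ differs from $P_-$ by $O(t^{4\gamma}\ell^{-1}\varrho^{-1})$. So $\chi P_-\chi$ is integrable, uniformly in $L$. By \eqref{in}, $P_+$ is integrable too.

For $\varrho=t^\delta$ we have $(\lambda_2-\lambda_1)J=0$. So this $J$ satisfies the hypothesis of Lemma~\ref{ds} for the pair $\lambda_1,\lambda_2$, in either order. The following lemma completes the proof of Proposition~\ref{slow}.

\begin{lemma}
Let $u$ be a localized asymptotic solution for $\lambda_1$ or $\lambda_2$. Then $F(\beta)u-u\to0$, and the norm of $u$ on $\{\hat G>t^\delta\}$ tends to zero.
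\end{lemma}

\begin{proof}
Let $u_1$ be an exact solution within $\epsilon$ of $u$ for large $t$. Since $\hat G\le Ct$ and $u$ is localized, $\limsup t^{-1}\|\hat Gu_1\|\le C\epsilon$.

Apply \eqref{comm} to $\frac12G^2$, whose second derivatives are bounded. Its Hessian is $dG^2$ plus $G$ times the Hessian of $G$. So the derivative of the expectation of $b_{G^2/2}$ is at least $\|bu_1\|^2-o(1)-CtN_t(u_1)$. The expectation itself is at most $C\|\hat Gu_1\|\,\|u_1\|_1$. The mean of $tN_t(u_1)$ over $[t_0,T]$ tends to zero, by \eqref{neg}. Therefore
\begin{equation}\label{small}
\liminf_{t\to\infty}\|bu_1\|^2\le C\epsilon .
\end{equation}

Now freeze the constants in $\beta$, putting $\beta_T=T^{2\gamma}b-T^\gamma$ for $t\ge T$. As in \eqref{out}, $\D F(\beta_T)\le0$ up to forms which are negligible uniformly in $T$. Applying this to the approximating solutions gives
\[
\langle u,F(\beta)u\rangle(T)\ge\limsup_{t\to\infty}\langle u,F(\beta_T)u\rangle(t)-o(1),\qquad T\to\infty .
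\]
For fixed $T$ we may take $\epsilon$ as small as we please in \eqref{small}. So the upper limit on the right is at least $F(-T^\gamma)\lim\|u\|^2$. Since $0\le F\le1$, this proves the first claim.

For the second, use \eqref{in} with $\varrho=\frac14t^\delta+CT$, where $C$ is so large that $\chi=1$ everywhere at time $T$. Since $P_+\ge0$ and $\chi P_-\chi$ is integrable,
\[
\liminf_{t\to\infty}\langle u,Ju\rangle(t)\ge\langle u,F(\beta)u\rangle(T)-o(1)=\lim\|u\|^2-o(1),\qquad T\to\infty .
\]
For large $t$ the operator $J$ is supported in $\{\hat G\le t^\delta\}$, and $J\le1$.
\end{proof}

\section{Wave operators}\label{S8}

Keep the notation of \S\ref{S7}. Choose $\zeta\in C_c^\infty(\cC)$ equal to $1$ at the cluster centres of all points in the support of $j_3$. On $\N_a$ let $W(t)$ be the operator in divergence form with symbol $\zeta(X/t)W$, where $W$ is given by \eqref{W}. Its tensor is a combination of parallel tensors with coefficients $t^{-1}f_\alpha(X/t)$, $f_\alpha\in C_c^\infty$, so it is of the type allowed in \eqref{evol}. Let $U(t)$ be the unitary evolution of $H_a+W(t)$, and put
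\[
U_0(t)=e^{-i(tH_a+\zeta(v)K_a\log t)}.
\]

\begin{lemma}\label{dollard}
The operators $U_0(t)^*U(t)$ converge strongly to a unitary operator. For $w\in\cH^1$, the family $U_0(t)w$ is localized if and only if $w\in1_\Theta(v)\cK_a$.
\end{lemma}

\begin{proof}
We have $tW(t)=\sum f_\alpha(X/t)P_\alpha+O(t^{-1})$, where the $P_\alpha$ are second order operators built from $v$, $\kappa$ and the $h_j^0$. Since $\omega(y)\cdot y=0$, it follows that $\sum f_\alpha(v)P_\alpha=\zeta(v)K_a$.

Under either evolution the Heisenberg derivative of $X-tv$ is $O(t^{-1})$ from $\cH^2$ to $L^2$. So $\|(X-tv)u(t)\|\le C\log t$ for a dense set of solutions. Moreover
\[
\|(f_\alpha(X/t)-f_\alpha(v))u\|\le Ct^{-1}(\|(X-tv)u\|+\|u\|).
\]
Hence on dense sets the derivatives of $U_0^*U$ and $U^*U_0$ are $O(t^{-2}\log t)$ in $\cH^{-2}$. Both families are bounded on $\cH^2$, so both converge strongly.

Under $U_0$ the centres have asymptotic velocity $v$. For fixed $v$ and $\kappa$, the $j$th factor evolves internally by $h_j$ for a time $t+O(\log t)$, up to a phase. So the second statement follows from Proposition~\ref{bound}.
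\end{proof}

In the main theorem $\Sigma_a^*$ denotes pull-back, extended by zero outside $\cU$. For $s=1$ it is the identity and $K_a=0$.

\begin{theorem}\label{main}
For every $k\ge1$ and every composition $a$ of $k$, the strong limit $\Omega_a$ in \eqref{wave} exists on $\cK_a$. It is isometric and intertwines $H_a$ with $H$. The ranges of the $\Omega_a$ are mutually orthogonal and together span $L^2(\N_k)$.
\end{theorem}

\begin{proof}
Let $s\ge2$ and fix $\Theta$. We first show that $\Sigma_a$ matches the localized asymptotic solutions of the two evolutions with absorption $\lambda_2$. On $\N_k$ we take $W(t)=0$.

Put $\vartheta=j_2(\x/t)\chi(\hat G/4t^\delta)$. On its support $R$ is comparable to $t$ and $\sigma\le Ct^\delta$. So $\ve\le Ct^{\delta-2}$, which is integrable. By Proposition~\ref{sep} the ratio of the two volume forms is $\varpi^2(1+O(\ve))$, where $\varpi=1+O(t^{-1})$ is a function of $X$ with gradient $O(t^{-2})$.

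Let $u_1$ be an exact solution on $\N_k$ with data in $\cH^2$, so that $\pa_tu_1$ is bounded in $L^2$. Regard $z=\varpi\vartheta u_1$ as a function on $\N_a$. Test the equation for $\vartheta u_1$ against $\varpi^{-1}w$, with $w\in\cH^1(\N_a)$. This shows that $z$ solves the equation on $\N_a$ up to an error in $\cH^{-1}$, made up of three parts.
\begin{enumerate}
\item[(i)] The differences between the forms and between the measures, and the gradient of $\varpi$, contribute $O(t^{\delta-2})$.
\item[(ii)] The difference between the absorptions is $O(t^{-3/4-\delta})$, since the positions differ by $O(1)$.
\item[(iii)] The derivatives of $\vartheta$ are $O(t^{-\delta})$ and are supported where $\lambda_2\ge1$. They contribute $O(t^{3/8-\delta}N_t(u_1)^{1/2})$.
\end{enumerate}
All three are integrable, the last because $2\delta-\frac34>1$. By Duhamel's formula in $\cH^{-1}$ and the bound in $\cH^1$, the family $z$ is an asymptotic solution.

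Now let $u$ be a localized asymptotic solution on $\N_k$. It is approximated by such $u_1$, and $\vartheta u-u\to0$ by Proposition~\ref{slow}. So $\vartheta u$ is a localized asymptotic solution on $\N_a$. The same argument works with the two manifolds exchanged.

Take $u_0\in\cH^1$ in the range of $\V(\Theta)$. Such states are dense in this range, and $u=e^{-itH}u_0$ is localized. By Proposition~\ref{slow} it is an asymptotic solution for $\lambda_2$. Transfer it to $\N_a$ and apply Proposition~\ref{slow} there to remove the absorption. Lemma~\ref{dollard} then gives $w\in1_\Theta(v)\cK_a$ with
\begin{equation}\label{asym}
\|e^{-itH}u_0-\Sigma_a^*U_0(t)w\|\longrightarrow0 .
\end{equation}
Conversely, starting from $w\in\cH^1\cap1_\Theta(v)\cK_a$ and taking the same steps in reverse, we obtain $u_0$ in the range of $\V(\Theta)$ satisfying \eqref{asym}. The norms agree since $\varpi\to1$, and $\zeta=1$ on $\Theta$.

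Thus $\Omega_a$ exists and maps $1_\Theta(v)\cK_a$ isometrically onto the range of $\V(\Theta)$, for every compact $\Theta\subset\cC$. By exhaustion it maps $\cK_a$ onto the range of $\V(\cC)$. For $s=1$ the corresponding statement, with the total diagonal in place of $\cC$, is Proposition~\ref{bound}. The intertwining property holds because $\log(t+t')-\log t\to0$.

Modulo permutations, the chambers of different compositions are disjoint. They cover $\E$ except for the points at which two distinct velocities have the same first component. Each such point lies in a chamber defined by rotated axes. By what we have just proved, $\V$ is absolutely continuous on that chamber, and there the exceptional points have Lebesgue measure zero. So the ranges of the $\Omega_a$ span $L^2(\N_k)$.
\end{proof}

\begin{corollary}
The Laplacian on $M_k$ has no singular continuous spectrum. The wave operators for $t\to-\infty$ also exist and are complete, so the scattering operator is unitary.
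\end{corollary}

\begin{proof}
The $\Omega_a$ commute with translations. So $h$ is the direct sum of its pure point part and of operators $\frac12|p|^2+E$ on cones in $\R^{3s-3}$ with $s\ge2$. Complex conjugation reverses the direction of time.
\end{proof}

\section{Geodesics}\label{S9}

The classical counterpart needs only \S\ref{S2} and \S\ref{S4}. It is the analogue for monopoles of the description of the Newtonian $n$-body problem by Marchal and Saari \cite{MaS}, with no exceptional orbits.

\begin{theorem}
Along every geodesic in $\N_k$ the zeros of the Higgs field divide, for large $t$, into clusters with charges $k_1,\dots,k_s$ and distinct limiting velocities $v_1,\dots,v_s$. The centre of the $j$th cluster satisfies
\[
\dot X_j=v_j+O(t^{-1}),\qquad X_j=v_jt+O(\log t),
\]
and its diameter is $O(t^{2/3})$.
\end{theorem}

\begin{proof}
By Lemma~\ref{hess}, the second derivative of $\hat G$ along the geodesic is the Hessian of $G$ in $(t,x)$ evaluated on $(1,\dot\x)$, up to $O(\ell^{-1}\|G''\|)$. For the function $G_1$ in the proof of Lemma~\ref{grafest} the first derivative is bounded, so this Hessian is integrable in $t$. As there, it follows that the derivative of $tf(\x/t)$ converges for each adapted $f\in C_c^\infty$. Hence $f(\x/t)$ converges, and so $\x/t$ converges modulo permutations.

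The positions with a common limit form a $ct$-cluster, so Proposition~\ref{force} gives $\ddot X_j=O(t^{-2})$. Finally put $G=\ell\,r((x-\pr_ax)/\ell)$ with $\ell=t^{2/3}$. Along the geodesic $\hat G=o(t)$, and its second derivative is at least $-Ct^{-4/3}$. Its first derivative is therefore at most $3Ct^{-1/3}$, and $\hat G=O(t^{2/3})$.
\end{proof}

\end{document}
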